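\documentclass[11pt]{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage[colorlinks=true,citecolor=blue,urlcolor=blue,linkcolor=blue]{hyperref}

\title{Exact bounds on lines with several angles\\ and on short vectors in integral lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand*{\abs}[1]{\lvert #1\rvert}
\newcommand*{\norm}[1]{\lVert #1\rVert}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\F}{\mathcal{F}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\maketitle

\begin{abstract}
Fix $k\geq 2$. We find the exact maximum number of lines in $\R^d$ that can be obtained with $k$ fixed angles when $d$ is large. It is $2^k\binom{d-1}{k}+O(d^{k-3})$, and only one set of angles and one configuration attain it. We also show that, for large $d$, no integral lattice of rank $d$ has more vectors of squared length $k$ than $\Z^d$.

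Both results rest on an analogue for spherical codes of the Deza--Erd\H{o}s--Frankl theorem on set systems.
\end{abstract}

\section{Introduction}
\paragraph{Background}
For a finite set $A\subset[0,1)$, let $N^{\pm}_A(d)$ be the largest number of lines through the origin of $\R^d$ such that the cosine of the angle between any two lies in~$A$. When $\abs{A}=1$, these are the equiangular lines with a prescribed angle studied by Lemmens and Seidel~\cite{LS}. More generally, unit vectors whose pairwise inner products lie in $L$ form an \emph{$L$-code}, and $N_L(d)$ denotes the size of the largest $L$-code in~$\R^d$. Taking both unit vectors on each line turns a system of lines into a code with $L=A\cup(-A)\cup\{-1\}$.

Codes with finite $L$ also come from lattices. A lattice is \emph{integral} if all its inner products are integers. Its vectors of squared length $k$, once normalized, form a code with $L=\{j/k: -k\leq j<k\}$. Write $r_d(k)$ for the number of vectors of squared length $k$ in~$\Z^d$.

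We consider two extremal problems in which $k$ is fixed and $d$ is large. Which $k$ angles admit the most lines, and how many? Which integral lattice has the most vectors of squared length~$k$?

\paragraph{Previously known bounds}
Delsarte, Goethals and Seidel \cite{DGS} proved that $N^{\pm}_A(d)=O(d^{2k})$ if $\abs{A}=k$, even when $A$ depends on~$d$. Bukh \cite{bukh} showed that for a single fixed angle the growth is linear, and conjectured a bound of order $d^k$ for $k$ fixed angles. The conjecture was proved by Keevash and Sudakov~\cite{KS}. The best estimate that we know of is due to Balla, Dr\"axler, Keevash and Sudakov~\cite{BDKS}: for fixed $\beta>0$ and $0\leq\alpha_1<\dots<\alpha_k<1$, and $L=[-1,-\beta]\cup\{\alpha_1,\dotsc,\alpha_k\}$,
\begin{equation}\label{eq:bdks}
  N_L(d)\leq 2^k(k-1)!\,(1+\alpha_1/\beta)\,d^k+o(d^k).
\end{equation}
The same paper answers the first question for $k=1$: the maximum is $2d-2$, and it is attained only for $A=\{1/3\}$. The case $k=1$ was then resolved angle by angle by Jiang, Tidor, Yao, Zhang and Zhao~\cite{JTYZZ}; see also~\cite{balla}.

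For $k=2$, Ganzhinov and Sz\"oll\H{o}si \cite{GS} constructed $2(d-1)(d-2)$ lines, whereas \eqref{eq:bdks} gives $(8+o(1))d^2$. They also considered more angles. For general $k$ their example takes the following form. Let $\mathcal{Z}_k(d)$ consist of the lines spanned by the vectors
\[
  (x,\,j/\sqrt{2}),\qquad x\in\Z^{d-1},\quad j\text{ odd},\quad \norm{x}^2+j^2/2=k+\tfrac12 .
\]
All inner products of these vectors lie in $\frac12+\Z$, so the cosines belong to
\[
  A_k=\Bigl\{\frac{1}{2k+1},\frac{3}{2k+1},\dotsc,\frac{2k-1}{2k+1}\Bigr\}.
\]
The number of lines is
\[
  Z_k(d)=\sum_{i\geq 0}r_{d-1}\bigl(k-2i(i+1)\bigr)=2^k\binom{d-1}{k}+O(d^{k-3}),
\]
and the error term vanishes for $k\leq 3$.

The second question is one of reverse Minkowski type. Regev and Stephens-Davidowitz \cite{RSD} proved that an integral lattice of rank $d$ has at most $2\binom{d+2k-2}{2k-1}$ vectors of squared length~$k$. For fixed $k$, inequality \eqref{eq:bdks} improves this to $(2^k(k-1)!+o(1))d^k$, which is still $k!\,(k-1)!$ times the count for~$\Z^d$. For $k\leq 2$ the exact answer follows from the classification of root systems. To our knowledge, even the leading constant was open in the first question for $k\geq 2$, and in the second for $k\geq 3$.

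\paragraph{New bounds}
We answer both questions exactly.

\begin{theorem}\label{thm:lines}
Let $k\geq 2$, and let $A\subset[0,1)$ have $k$ elements. If $d$ is large enough in terms of $A$, then $N^{\pm}_A(d)\leq Z_k(d)$. Equality holds only for $A=A_k$, and only for configurations isometric to $\mathcal{Z}_k(d)$.
\end{theorem}

\begin{theorem}\label{thm:lattice}
Let $k\geq 2$. If $d$ is large enough in terms of $k$, then every integral lattice of rank $d$ has at most $r_d(k)$ vectors of squared length~$k$. Equality holds only if, up to isometry, these are exactly the vectors of squared length $k$ in~$\Z^d$.
\end{theorem}

Both theorems come from a result about arbitrary finite~$L$. For positive reals we write $\delta\mid\delta'$ if $\delta'/\delta$ is an integer.

\begin{theorem}\label{thm:codes}
Let $L\subset[-1,-\beta]\cup[0,1)$ be finite, where $0<\beta\leq 1$. Let $\alpha_1<\dots<\alpha_k$ be its nonnegative elements, where $k\geq 1$. Put $\alpha_{k+1}=1$, $\delta_i=\alpha_{i+1}-\alpha_i$ and $p=\lfloor\alpha_1/\beta\rfloor+1$. Then
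\[
  N_L(d)\leq p\prod_{i=1}^k\frac{2\delta_i d}{1-\alpha_i}+O(d^{k-1}).
\]
Moreover, $N_L(d)=O(d^{k-1})$ unless $\delta_1\mid\delta_2\mid\dots\mid\delta_k$.
\end{theorem}

Deza, Erd\H{o}s and Frankl \cite{DEF} proved a product bound and the same divisibility condition for uniform set systems with $k$ intersection sizes. For $k=1$, the bound with leading term $2pd$ is from~\cite{BDKS}, and its sharpness is studied in~\cite{LSZ}. For $L=\{\alpha_1,\alpha_2\}$, the divisibility condition goes back to Larman, Rogers and Seidel~\cite{LRS}. Theorem~\ref{thm:codes} also determines the order of growth for every pair of angles.

\begin{corollary}\label{cor:two}
Let $A=\{\alpha_1,\alpha_2\}$ with $0\leq\alpha_1<\alpha_2<1$. Then $N^{\pm}_A(d)=\Theta(d^2)$ if $(1-\alpha_1)/(\alpha_2-\alpha_1)$ is an integer, and $N^{\pm}_A(d)=\Theta(d)$ otherwise.
\end{corollary}

Section~\ref{sec:codes} contains the proofs of Theorem~\ref{thm:codes} and Corollary~\ref{cor:two}. In Section~\ref{sec:exact} we deduce Theorems~\ref{thm:lines} and~\ref{thm:lattice}. Some remaining questions are collected in Section~\ref{sec:open}.

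\section{Proof of Theorem~\protect\ref{thm:codes}}\label{sec:codes}
\paragraph{Proof sketch}
The starting point is the idea of Bukh~\cite{bukh}. Ramsey's theorem supplies a large regular simplex in the code, and projecting onto its span shows that other vectors must attach to it almost uniformly. Only boundedly many essentially different simplices of the lowest level can coexist, for otherwise one could choose too many vectors with negative inner products.

We apply this to simplices of all levels $\alpha_1,\dotsc,\alpha_k$ at once, and treat each large simplex as an additional vector. Such a vector plays the part of the kernel of a sunflower in a set system, and it has a link consisting of the code vectors that ``contain'' it. We compare links of consecutive levels by a rank estimate, which yields one factor of the product at each step. We then show that in a large link a positive proportion of the vectors are sums of kernels of the next level. This yields divisibility.

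Replacing large cliques by additional vectors is familiar from work of Hoffman~\cite{hoffman}, and is used for codes with $k=1$ in~\cite{JTYZZ2,LSZ}. The trace estimate for the rank was applied to codes in~\cite{BDKS}. Lemma~\ref{lem:product} follows the pattern of the Erd\H{o}s--Rado argument~\cite{ER}, and the random selection in Lemma~\ref{lem:divide} is in the spirit of F\"uredi~\cite{furedi}.

\paragraph{Proof details}
Let $P\subset\R^d$ be an $L$-code. Implicit constants depend only on $L$ and~$\beta$. Let $\eta$ be the smallest distance between two elements of $L\cup\{1\}$, and put
\[
  K=32/\eta^2,\qquad \ell=\lfloor 2/\eta^2\rfloor .
\]
A \emph{simplex of level $\alpha$} is a subset of $P$ all of whose pairwise inner products equal~$\alpha$. If $\alpha\geq 0$, its Gram matrix is positive definite, so it has at most $d$ members. A simplex is \emph{large} if it has at least $t$ members, where the constant $t$ is chosen in the next lemma.

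A \emph{node} is either a point of $P$ or a large simplex. The level of a point is $\alpha_{k+1}=1$. A node \emph{lies in} a set $Y$ if it is a point of $Y$ or a subset of~$Y$. Let $z_x$ be the centroid of the node $x$, and let $[x,y]$ be the element of $L\cup\{1\}$ nearest to $\langle z_x,z_y\rangle$, taking the smaller one in case of a tie. For two points this is their inner product.

\begin{lemma}\label{lem:attach}
If $t$ is a sufficiently large constant, then the following hold.
\begin{enumerate}
\item[(i)] For every node $x$ and every large simplex $S$, we have $[x,s]=[x,S]$ for all but at most $K$ members $s\in S$.
\item[(ii)] The matrix of the numbers $[x,y]$ on any set of at most $\max(\ell+3,p+1)$ nodes is positive semidefinite.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $t>8K/\eta$. Suppose for the moment that for some $\varepsilon\leq 2K/t$ we have
\begin{equation}\label{eq:round}
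  \bigl\lvert\langle z_x,s\rangle-[x,s]\bigr\rvert\leq\varepsilon\qquad\text{for all }s\in S .
\end{equation}
Choose a maximal collection of disjoint pairs $\{s,s'\}\subset S$ with $[x,s]\neq[x,s']$. The differences $s-s'$ are mutually orthogonal and have length at most~$2$. Each of them satisfies $\abs{\langle z_x,s-s'\rangle}\geq\eta/2$. As $\norm{z_x}\leq 1$, Bessel's inequality shows that there are at most $16/\eta^2=K/2$ pairs. The unpaired members share one value $\gamma$ of $[x,s]$. Averaging over $S$ gives
\[
  \abs{\langle z_x,z_S\rangle-\gamma}\leq\varepsilon+2K/t<\eta/2,
\]
so $\gamma=[x,S]$.

If $x$ is a point, then \eqref{eq:round} holds with $\varepsilon=0$. The last display, applied to all points and all large simplices, then gives \eqref{eq:round} for every node $x$ with $\varepsilon=2K/t$. This proves~(i), and shows that $\abs{\langle z_x,z_y\rangle-[x,y]}\leq 4K/t$ for all nodes $x,y$.

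There are finitely many matrices of bounded order with entries in $L\cup\{1\}$. Those that are not positive semidefinite are bounded away from all Gram matrices. So (ii) holds once $t$ is large enough.
\end{proof}

If $S$ is a large simplex of level $\alpha$, then $[S,S]=[s,S]=\alpha$ for $s\in S$. In particular $\alpha\geq 0$. By~(ii), two nodes $S,T$ of the same level $\alpha$ satisfy $[S,T]\leq\alpha$. If $[S,T]=\alpha$, we call them \emph{equivalent}; in that case (ii) implies that $[x,S]=[x,T]$ for every node~$x$.

For a large simplex $S$ of level $\alpha$ and a node $x$, define
\[
  X_S=\{v\in P:[v,S]=\alpha\},\qquad X_S(x)=\{v\in X_S:[x,v]\neq[x,S]\}.
\]
We call $X_S$ the \emph{link} of~$S$. It contains $S$, and equivalent simplices have the same link.

\begin{lemma}\label{lem:link}
Let $S$ be a large simplex of level $\alpha$. Every large simplex in $X_S$ has level at least $\alpha$, and every large simplex in $X_S(x)$ has level greater than~$\alpha$.
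\end{lemma}
\begin{proof}
Let $T\subset X_S$ be a large simplex. By Lemma~\ref{lem:attach}, $[T,S]=\alpha$ and
\[
  0\leq[T,T]-2[T,S]+[S,S]=[T,T]-\alpha .
\]
If $T$ has level $\alpha$, it is equivalent to~$S$. Then $[x,v]=[x,T]=[x,S]$ for some $v\in T$, and so $T\not\subset X_S(x)$.
\end{proof}

The next lemma bounds a code by the sizes of its simplices. For $k=1$ its proof is a version of the iteration in~\cite{bukh}.

\begin{lemma}\label{lem:product}
Let $Y\subset P$ and $s_1,\dotsc,s_k\geq 1$. Suppose that, for each $j$, the simplices of level $\alpha_j$ in $Y$ have at most $s_j$ members. Then $\abs{Y}=O(s_1s_2\dotsm s_k)$.
\end{lemma}
\begin{proof}
We prove the following by downward induction on $i=k+1,\dotsc,1$: if $Y$ has no simplex with $q$ members and level below $\alpha_i$, then $\abs{Y}=O_q(s_i\dotsm s_k)$. The lemma is the case $i=1$, $q=t$. The case $i=k+1$ is Ramsey's theorem.

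Let $i\leq k$. By Ramsey's theorem there is $\rho=\rho(q,L)$ such that any $\rho$ points of $P$ include a simplex with $q$ members. Fix an integer $q'>\max(t,q,K\rho)$. Consider the inclusion-maximal simplices of level $\alpha_i$ in $Y$ that have at least $q'$ members, and let $S_1,\dotsc,S_n$ represent their equivalence classes.

We claim that $n<\rho$. Otherwise, choose $v_j\in S_j$ for $j=1,\dotsc,\rho$ in turn, so that
\[
  \langle v_h,v_j\rangle=[v_h,S_j]\ \text{ for }h<j,\qquad [v_j,S_h]=[S_j,S_h]\ \text{ for }j<h\leq\rho .
\]
This is possible because each condition excludes at most $K$ members of~$S_j$. Then $\langle v_h,v_j\rangle=[S_h,S_j]<\alpha_i$ for all $h\neq j$. So these points include a simplex with $q$ members and level below $\alpha_i$, which is a contradiction.

The set $Y\setminus\bigcup_j X_{S_j}$ has no simplex with $q'$ members and level below $\alpha_{i+1}$. By the maximality of $S_j$, each point of $Y\cap X_{S_j}$ belongs to $X_{S_j}(s)$ for some $s\in S_j$. By Lemma~\ref{lem:link}, the set $X_{S_j}(s)$ has no large simplex of level below $\alpha_{i+1}$. We have thus covered $Y$ by at most $1+\rho s_i$ of its subsets, and by induction each of them has $O_q(s_{i+1}\dotsm s_k)$ points.
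\end{proof}

Taking $s_j=t$ for $j\leq i$ and $s_j=d$ for $j>i$, we see that
\begin{equation}\label{eq:small}
  \abs{Y}=O(d^{k-i})\quad\text{if $Y$ has no large simplex of level at most $\alpha_i$.}
\end{equation}
In particular, for a large simplex $S$ of level $\alpha_i$ and any node $x$,
\begin{equation}\label{eq:generic}
  \abs{X_S}=O(d^{k-i+1})\qquad\text{and}\qquad\abs{X_S(x)}=O(d^{k-i}).
\end{equation}

In the next three lemmas, $S$ is a large simplex of level~$\alpha_i$. For nodes $x,y$ lying in $X_S$ we put
\[
  (x,y)=[x,y]-\alpha_i,
\]
and extend this bilinearly to formal linear combinations of nodes. Since $[x,S]=[y,S]=[S,S]=\alpha_i$, we have $(x,y)=[x-S,y-S]$. So this form is positive semidefinite on any $\ell+2$ nodes. If $T,T'$ are inequivalent nodes of level $\alpha_{i+1}$ lying in $X_S$, then
\[
  (T,T)=\delta_i\qquad\text{and}\qquad(T,T')\leq 0,
\]
because no element of $L$ is strictly between $\alpha_i$ and~$\alpha_{i+1}$.

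\begin{lemma}\label{lem:bessel}
Let $T_1,\dotsc,T_n$ be pairwise inequivalent nodes of level $\alpha_{i+1}$ lying in $X_S$, and let $u\in X_S$. Then
\[
  \sum_{j=1}^n(u,T_j)^2\leq 2\delta_i(1-\alpha_i),
\]
and at most $\ell$ of the terms are nonzero.
\end{lemma}
\begin{proof}
Put $c_j=(u,T_j)$, and discard the nodes with $c_j=0$. First suppose that $n\leq\ell+1$. Let $w=\sum c_jT_j$ and $w'=\sum\abs{c_j}T_j$. Then
\[
  (w,w)\leq(w,w)+(w',w')=2\delta_i\sum_j c_j^2+\sum_{j\neq h}\bigl(c_jc_h+\abs{c_jc_h}\bigr)(T_j,T_h)\leq 2\delta_i\sum_j c_j^2 .
\]
Since $(u,w)=\sum c_j^2$ and $(u,u)=1-\alpha_i$, the Cauchy--Schwarz inequality gives the required bound. Each $c_j^2$ is at least $\eta^2$, and the bound is at most~$2$, so $n\leq\ell$. Hence there cannot be $\ell+1$ nonzero terms, and the initial assumption always holds.
\end{proof}

For $i\leq k$, let $M_i$ be the largest size of a link of a large simplex of level $\alpha_i$, or $0$ if there is no such simplex. Put $M_{k+1}=1$.

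\begin{lemma}\label{lem:step}
For $1\leq i\leq k$ we have
$M_i\leq\dfrac{2\delta_i d}{1-\alpha_i}\,M_{i+1}+O(d^{k-i})$.
\end{lemma}
\begin{proof}
Fix $u\in X_S$. We claim that
\begin{equation}\label{eq:row}
  \sum_{v\in X_S}(u,v)^2\leq 2\delta_i(1-\alpha_i)M_{i+1}+O(d^{k-i-1}).
\end{equation}
For $i=k$ this is Lemma~\ref{lem:bessel}, applied to the points of $X_S$, and there is no error term.

Let $i<k$. The nonzero terms in \eqref{eq:row} are those with $v\in X_S(u)$. Let $T_1,\dotsc,T_n$ represent the equivalence classes of large simplices of level $\alpha_{i+1}$ in $X_S(u)$. Each has $(u,T_j)\neq 0$, so $n\leq\ell$. The set $X_S(u)\setminus\bigcup_j X_{T_j}$ has no large simplex of level at most $\alpha_{i+1}$, and so it has $O(d^{k-i-1})$ points by~\eqref{eq:small}. By~\eqref{eq:generic}, all but $O(d^{k-i-1})$ points $v\in X_{T_j}$ satisfy $\langle u,v\rangle=[u,T_j]$. The left side of \eqref{eq:row} is therefore at most $M_{i+1}\sum_j(u,T_j)^2+O(d^{k-i-1})$, and the claim follows from Lemma~\ref{lem:bessel}.

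The symmetric matrix $B$ with entries $(u,v)$, for $u,v\in X_S$, has rank at most $d+1$ and trace $(1-\alpha_i)\abs{X_S}$. From $(\tr B)^2\leq\rank B\cdot\tr B^2$ and \eqref{eq:row} we obtain
\[
  \abs{X_S}\leq(d+1)\Bigl(\frac{2\delta_i}{1-\alpha_i}M_{i+1}+O(d^{k-i-1})\Bigr).
\]
As $M_{i+1}=O(d^{k-i})$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:divide}
If $i<k$ and $\delta_i\nmid\delta_{i+1}$, then $M_i=O(d^{k-i})$.
\end{lemma}
\begin{proof}
Let $\F$ be a set of representatives of the equivalence classes of large simplices of level $\alpha_{i+1}$ in~$X_S$. For $u\in X_S$ put
\[
  \F(u)=\{T\in\F:u\in X_T\}=\{T\in\F:(u,T)=\delta_i\}.
\]
Form $\F'\subset\F$ by keeping each element independently with probability~$1/2$. Let $X'$ consist of those $u\in X_S$ for which
\[
  \F(u)\subset\F'\qquad\text{and}\qquad(u,T)=0\ \text{ for all }T\in\F'\setminus\F(u).
\]
By Lemma~\ref{lem:bessel}, this event depends on at most $\ell$ of the random choices, and it has probability at least~$2^{-\ell}$. So we may fix $\F'$ with $\abs{X'}\geq 2^{-\ell}\abs{X_S}$. For $u,v\in X'$ define
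\[
  R(u,v)=(u,v)-\delta_i\abs{\F(u)\cap\F(v)} .
\]

We first show that each row of $R$ has $O(d^{k-i-1})$ nonzero entries. Fix $u\in X'$ and $T\in\F(u)$. By~\eqref{eq:generic}, all but $O(d^{k-i-1})$ points $v\in X_T\cap X'$ satisfy $(u,v)=(u,T)=\delta_i$ and $(T',v)=(T',T)\leq 0$ for every other $T'\in\F(u)$. These points have $R(u,v)=0$.

It remains to count the set $Y$ of those $v\in X'$ with $\F(u)\cap\F(v)=\emptyset$ and $(u,v)\neq 0$. As $Y\subset X_S(u)$, it has no large simplex of level at most~$\alpha_i$. Suppose it has a large simplex $T^*$ of level $\alpha_{i+1}$, and let $T\in\F$ be equivalent to~$T^*$. For $v\in T^*$ we have $T\in\F(v)\subset\F'$. Also $(u,T)=(u,T^*)\neq 0$, and so $T\in\F(u)$ by the definition of~$X'$. This contradicts $v\in Y$. Hence $\abs{Y}=O(d^{k-i-1})$ by~\eqref{eq:small}.

Next, for $u\in X'$ put $w_u=u-\sum_{T\in\F(u)}T$. Since $(T,T')\leq 0$ for distinct $T,T'\in\F$,
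\begin{equation}\label{eq:residual}
  0\leq(w_u,w_u)\leq(u,u)-\delta_i\abs{\F(u)}=R(u,u).
\end{equation}
Split $X'$ into $X_+=\{u:R(u,u)>0\}$ and $X_0=\{u:R(u,u)=0\}$.

Because the rows of $R$ are sparse, we can greedily choose a subset of $X_+$ of size $\Omega(\abs{X_+}/d^{k-i-1})$ on which $R$ is diagonal. On this subset the matrix with entries $(u,v)$ is the sum of a positive diagonal matrix and the positive semidefinite matrix with entries $\delta_i\abs{\F(u)\cap\F(v)}$. It is therefore nonsingular. Its rank is at most $d+1$, so $\abs{X_+}=O(d^{k-i})$.

If $u,v\in X_0$, possibly equal, then $(w_u,w_u)=0$ by~\eqref{eq:residual}, and hence $(w_u,v)=0$. Thus
\[
  (u,v)=\sum_{T\in\F(u)}(T,v)\in\delta_i\Z .
\]
By assumption $\alpha_{i+2}-\alpha_i=\delta_i+\delta_{i+1}$ is not in $\delta_i\Z$. If $i=k-1$, taking $u=v$ shows that $X_0$ is empty. If $i<k-1$, then no two points of $X_0$ have inner product $\alpha_{i+2}$. We apply Lemma~\ref{lem:product} with $s_j=t$ for $j<i$, with $s_{i+2}=1$, and with $s_j=d$ for the remaining $k-i$ indices. In either case $\abs{X_0}=O(d^{k-i})$, and so $\abs{X_S}\leq 2^{\ell}\abs{X'}=O(d^{k-i})$.
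\end{proof}

We can now prove Theorem~\ref{thm:codes}. Inequivalent large simplices $S,S'$ of level $\alpha_1$ satisfy $[S,S']\leq-\beta$. If there were $p+1$ pairwise inequivalent ones, then Lemma~\ref{lem:attach}(ii), applied to their sum, would give $0\leq(p+1)(\alpha_1-p\beta)$, which is false. So there are at most $p$ links of level~$\alpha_1$. By~\eqref{eq:small}, only $O(d^{k-1})$ points lie outside them. Hence
\begin{equation}\label{eq:top}
  \abs{P}\leq pM_1+O(d^{k-1}).
\end{equation}
Applying Lemma~\ref{lem:step} for $i=1,\dotsc,k$ gives the product bound. If $\delta_i\nmid\delta_{i+1}$ for some $i<k$, then Lemma~\ref{lem:divide} and $i-1$ applications of Lemma~\ref{lem:step} give $M_1=O(d^{k-1})$. This proves Theorem~\ref{thm:codes}.

\begin{proof}[Proof of Corollary~\ref{cor:two}]
The upper bounds follow from Theorem~\ref{thm:codes}. A simplex of level $\alpha_1$ gives $d$ lines. If $m=(1-\alpha_1)/\delta_1$ is an integer, greedily choose $\Omega(d^2)$ subsets of $\{1,\dotsc,d-1\}$ of size $m$, any two of which share at most one element. The vectors $\sqrt{\alpha_1}\,e_d+\sqrt{\delta_1}\sum_{j\in J}e_j$, with $J$ ranging over these subsets, span the required lines.
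\end{proof}

\section{Proofs of Theorems~\protect\ref{thm:lines} and~\protect\ref{thm:lattice}}\label{sec:exact}
\paragraph{Proof sketch}
An extremal code comes within $O(d^{k-1})$ of the bound in Theorem~\ref{thm:codes}. This forces the levels to be equally spaced, and forces some link of level $\alpha_k$ to have nearly $2d$ points. Such a link contains a cross-polytope of almost full dimension. Its axes serve as coordinates, in which every vector of the code is integral. Only boundedly many dimensions are left over, and a direct count shows that using them is wasteful.

\paragraph{Proof details}
Let $k\geq 2$, and let $d$ be large. We treat two cases together. In the \emph{line case}, $P$ consists of the unit vectors on at least $Z_k(d)$ lines with cosines in $A$, and $L=A\cup(-A)\cup\{-1\}$. In the \emph{lattice case}, $P$ consists of the normalized vectors of squared length $k$ of an integral lattice of rank $d$, there are at least $r_d(k)$ of them, and $L=\{j/k:-k\leq j<k\}$. In both cases $P=-P$. It suffices to show that $P$ is contained in the asserted extremal configuration, and that $A=A_k$ in the line case.

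In the line case $p=1$ if $\alpha_1=0$, and otherwise we take $\beta=\alpha_1$, so that $p=2$. Since $\abs{P}\geq 2^{k+1}\binom{d-1}{k}$, Theorem~\ref{thm:codes} gives $\delta_1\mid\dots\mid\delta_k$. Therefore
\[
  1-\alpha_i=\delta_i+\dots+\delta_k\geq(k-i+1)\delta_i,
\]
and the main term in Theorem~\ref{thm:codes} is at most $p(2d)^k/k!$, with equality only if all the $\delta_i$ are equal. It follows that $\alpha_1>0$ and $\delta_1=\dots=\delta_k$. In the lattice case $\alpha_1=0$, $p=1$, and again all the $\delta_i$ are equal. So in both cases
\begin{equation}\label{eq:near}
  \abs{P}\geq p\,(2d)^k/k!-O(d^{k-1}).
\end{equation}

Put $a=\alpha_1/\delta_1$, and scale all vectors by $\delta_1^{-1/2}$. We keep the terminology of the previous section, so level $\alpha_i$ now corresponds to inner product $a+i-1$. The vectors of $P$ have squared length $a+k$, and all their inner products lie in $\pm\{a,a+1,\dotsc,a+k\}$.

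By \eqref{eq:top} and \eqref{eq:near}, there is a large simplex $S$ of level $\alpha_1$ with $\abs{X_S}\geq(2d)^k/k!-O(d^{k-1})$.

\begin{lemma}\label{lem:cross}
There are a vector $c$ and orthonormal vectors $e_1,\dotsc,e_m$, with $m\geq d-O(1)$, such that $c+e_j\in X_S$ and $c-e_j\in X_S$ for all~$j$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:step} for $i=1,\dotsc,k-1$ to the code $X_S$ in place of~$P$. It gives
\[
  \abs{X_S}\leq\frac{(2d)^{k-1}}{k!}M_k+O(d^{k-1}).
\]
So in this code there is a link $W$ of level $\alpha_k$ with $\abs{W}\geq 2d-O(1)$. For $u,v\in W$ write $(u,v)=\langle u,v\rangle-(a+k-1)$. Then $(u,u)=1$. For $u\neq v$, the number $(u,v)$ is either $0$ or at most $-1$, because $k\geq 2$. By Lemma~\ref{lem:bessel}, $\sum_{v\in W}(u,v)^2\leq 2$. Hence $W$ consists of disjoint pairs $\{u_j,u_j'\}$ with $(u_j,u_j')=-1$, where $j=1,\dotsc,m$, together with some unpaired points, and $(u,v)=0$ for all other distinct $u,v$.

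Removing one point of each pair leaves a simplex of level $\alpha_k$. So $\abs{W}-m\leq d$, that is, $m\geq d-O(1)$. On linear combinations whose coefficients sum to zero, the form $(\cdot,\cdot)$ agrees with the inner product. It follows that the vectors $e_j=(u_j-u_j')/2$ are orthonormal, and that $u_j+u_j'-u_h-u_h'$ has length zero for all $j,h$. We let $c$ be the common midpoint of the pairs.
\end{proof}

\begin{lemma}\label{lem:half}
In the line case $a=1/2$, and hence $A=A_k$.
\end{lemma}
\begin{proof}
Let $Q=\{v\in X_S:\langle v,c\rangle=a\}$. By~\eqref{eq:generic}, all but $O(d^{k-1})$ points of $X_S$ have inner product $a$ with both $c+e_1$ and $c-e_1$. So $\abs{Q}=\Omega(d^k)$.

For $v\in Q$ put $x_j(v)=\langle v,e_j\rangle$. Both $a+\abs{x_j(v)}$ and $a-\abs{x_j(v)}$ are inner products of vectors of~$P$. The first is positive, and so $x_j(v)$ is an integer. Suppose that $\abs{x_j(v)}=1$ for some $v$ and~$j$. Then $a-1$ is an inner product that is smaller than $a$, so $1-a\in\{a,a+1,\dotsc\}$. As $a>0$, this gives $a=1/2$.

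Suppose instead that no $x_j(v)$ equals $\pm1$, and consider a simplex of level $\alpha_k$ in~$Q$. Any two of its members are at distance $\sqrt2$, so their integer vectors $x(v)=(x_1(v),\dotsc,x_m(v))$ differ by at most $1$ in each coordinate. Hence all these integer vectors have the same support. Since they have bounded length, there are $O(1)$ of them. The members with a given $x(v)$ are affinely independent and lie in an affine subspace of dimension $d-m=O(1)$. So the simplex has $O(1)$ members. Lemma~\ref{lem:product} now gives $\abs{Q}=O(d^{k-1})$, a contradiction.
\end{proof}

We now finish both proofs. We have $a=0$ in the lattice case and $a=1/2$ in the line case, so all inner products of vectors of $P$ lie in $a+\Z$.

Let $v\in P$ and $x_j=\langle v,e_j\rangle$. Since $\langle v,c\rangle\pm x_j\in a+\Z$, all the numbers $2x_j$ and $x_j-x_h$ are integers. As $\sum x_j^2\leq a+k<m/4$, some $x_j$ is zero, and so all the $x_j$ are integers. Extend $e_1,\dotsc,e_m$ to a maximal orthonormal system of vectors that have integer inner products with every vector of~$P$. We continue to write $m$ for its size.

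Each $v\in P$ now has the form $(x,y)$ with $x\in\Z^m$ and $y\in\R^{d-m}$. Let $Y$ be the set of all $y$ that occur. Then $Y=-Y$, and $\langle y,y'\rangle\in a+\Z$ for all $y,y'\in Y$, equal or not. So distinct elements of $Y$ are at distance at least~$1$. They lie in a bounded ball of bounded dimension, and hence $\abs{Y}=O(1)$. With $Y_j=\{y\in Y:\norm{y}^2=a+j\}$ we have
\begin{equation}\label{eq:count}
  \abs{P}\leq\sum_{j=0}^k r_m(k-j)\abs{Y_j}.
\end{equation}

Since $r_m(k-j)=O(d^{k-j})$, the set $Y_0$ contains some vector~$y_0$. If $a=0$, then $Y_0=\{0\}$. If $a=1/2$, then $Y_0=\{\pm y_0\}$ by the Cauchy--Schwarz inequality. Thus $\abs{Y_0}=2a+1$ and $m\leq d-2a$.

The set $Y_1$ is empty. Indeed, if $y\in Y_1$, then $\langle y,y_0\rangle=\pm a$ by the Cauchy--Schwarz inequality, and after replacing $y$ by $-y$ we may take the sign to be positive. Then $y-y_0$ is a unit vector that is orthogonal to $e_1,\dotsc,e_m$ and has integer inner products with all of~$P$. This contradicts maximality.

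Now \eqref{eq:count} and our assumption on the size of $P$ give
\[
  (2a+1)\,r_{d-2a}(k)\leq\abs{P}\leq(2a+1)\,r_m(k)+O(d^{k-2}).
\]
Counting vectors with entries in $\{0,1\}$ shows that $r_{m+1}(k)-r_m(k)\geq\binom{m}{k-1}=\Omega(d^{k-1})$. Therefore $m=d-2a$.

In the lattice case $m=d$, and so $P\subset\Z^d$. This proves Theorem~\ref{thm:lattice}. In the line case $m=d-1$, so each $y\in Y$ is a real number, and $y_0=\pm1/\sqrt2$. The condition $yy_0\in\frac12+\Z$ says that $y$ is an odd multiple of $1/\sqrt2$. All our lines thus belong to $\mathcal{Z}_k(d)$, which proves Theorem~\ref{thm:lines}.

\section{Open problems}\label{sec:open}
\begin{itemize}
\item Our proofs use Ramsey's theorem repeatedly, so the dimension from which Theorems~\ref{thm:lines} and~\ref{thm:lattice} apply is enormous. Some restriction is needed: the lattice $E_8$ has $240$ vectors of squared length $2$, while $r_8(2)=112$. Does Theorem~\ref{thm:lattice} hold as soon as $d$ exceeds a polynomial in~$k$?

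\item Theorem~\ref{thm:lines} identifies the best set of $k$ angles, but it does not give the asymptotics of $N^{\pm}_A(d)$ for other sets~$A$. For two angles, Corollary~\ref{cor:two} leaves only the constant factor undetermined. Does $N^{\pm}_A(d)/d^2$ always converge when $\abs{A}=2$, and what is the limit for $A=\{0,1/m\}$?

\item Theorem~\ref{thm:codes} suggests that codes with a fixed finite $L$ behave like set systems, up to constant factors. Suppose that $L$ is rational. Is there an integer $n$ such that $N_L(d)$ has the same order as the largest family of $n$-element subsets of a $d$-element set whose intersection sizes lie in~$nL$?
\end{itemize}

\end{document}
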